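\documentclass[oneside,a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Kohler-Jobin inequalities for the buckling load\\ and the clamped plate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in dimensions two and three, the ball minimizes both the buckling load and the fundamental frequency of a clamped plate among all bounded open sets with prescribed first Dirichlet eigenvalue. We assume nothing about the boundary, the topology or the sign of the plate eigenfunctions, and we identify the equality cases. The analogues of the Kohler-Jobin inequality for the two plate problems follow, and so does the P\'olya--Szeg\H{o} buckling conjecture in these dimensions. The main idea is to compare a function, at each point, with the translate and multiple of the plate eigenfunction of the ball that has the same value and gradient there.
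\end{abstract}

\tableofcontents

\section{Introduction}

Several isoperimetric inequalities of mathematical physics become stronger, and remain true, when the volume constraint is replaced by a spectral one. Let $\Omega\subset\R^n$ be a bounded, non-empty open set, with first Dirichlet eigenvalue $\lambda_1(\Omega)$ and torsional rigidity $T(\Omega)$, and let $B$ be any ball. The Kohler-Jobin inequality \cite{KJ,Br},
\begin{equation}\label{KJ}
 T(\Omega)^{\frac2{n+2}}\lambda_1(\Omega)\ge T(B)^{\frac2{n+2}}\lambda_1(B),
\end{equation}
improves the Faber--Krahn inequality in this way. Chiti's inequality \cite{Ch} is of the same kind, since it compares $\Omega$ with the ball having the same $\lambda_1$. Amato, Barbato, Cristoforoni, Masiello, Nitsch, Trombetti and Villone \cite{Am} recently treated these two results together and proved stability estimates for both.

This paper establishes inequalities of this kind for the two classical fourth-order eigenvalues. These are the buckling load and the first eigenvalue of the clamped plate,
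\[
 \Lambda_1(\Omega)=\min_{\varphi\in H^2_0(\Omega)\setminus\{0\}}\frac{\int_\Omega|\Delta\varphi|^2}{\int_\Omega|\nabla\varphi|^2},
 \qquad
 \Gamma_1(\Omega)=\min_{\varphi\in H^2_0(\Omega)\setminus\{0\}}\frac{\int_\Omega|\Delta\varphi|^2}{\int_\Omega\varphi^2}.
\]

Here even the volume constraint is delicate, because first eigenfunctions can change sign and rearrangement does not preserve $H^2_0$. Rayleigh conjectured that the disk minimizes $\Gamma_1$ for given area, and P\'olya and Szeg\H{o} \cite{PS} conjectured the same for $\Lambda_1$. Szeg\H{o} \cite{Sz} proved both statements for sets whose first eigenfunction has one sign. Building on work of Talenti \cite{Ta}, Nadirashvili \cite{Na} proved Rayleigh's conjecture for $n=2$, and Ashbaugh and Benguria \cite{AB95} proved it for $n=2,3$. For the buckling load, Ashbaugh and Laugesen \cite{AL} obtained a bound with a non-optimal constant. Weinberger and Willms showed that a smooth, simply connected planar minimizer must be a disk; see \cite{ABu}.

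With $\lambda_1$ prescribed, the closest earlier results known to us are Weinstein's inequality $\Gamma_1\ge\lambda_1^2$ and Payne's inequalities $\Lambda_1\ge\lambda_2$ and $\Gamma_1\ge\lambda_1\Lambda_1$ (see \cite{Pa,AL}). For general sets they bound $\Lambda_1/\lambda_1$ and $\Gamma_1/\lambda_1^2$ from below by $1$. Our main theorem gives the minimum of both ratios.

\begin{theorem}\label{main}
Let $n\in\{2,3\}$. For every bounded, non-empty open set $\Omega\subset\R^n$,
\begin{equation}\label{ratios}
 \frac{\Lambda_1(\Omega)}{\lambda_1(\Omega)}\ge\frac{\Lambda_1(B)}{\lambda_1(B)}
 \qquad\text{and}\qquad
 \frac{\Gamma_1(\Omega)}{\lambda_1(\Omega)^2}\ge\frac{\Gamma_1(B)}{\lambda_1(B)^2}.
\end{equation}
Equality holds in either inequality if and only if some connected component of $\Omega$ is a ball whose first Dirichlet eigenvalue is $\lambda_1(\Omega)$.
\end{theorem}

The two constants are $2.538\dots$ and $3.120\dots$ for $n=2$, and $2.045\dots$ and $2.440\dots$ for $n=3$. Together with \eqref{KJ}, the theorem gives the Kohler-Jobin inequality for plates.

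\begin{corollary}\label{corKJ}
Let $n\in\{2,3\}$. Among bounded open sets with prescribed torsional rigidity, the ball minimizes both $\Lambda_1$ and $\Gamma_1$.
\end{corollary}

In the same way, the Faber--Krahn inequality turns Theorem \ref{main} into the weaker statements conjectured by Rayleigh and by P\'olya and Szeg\H{o}; see Section \ref{cons}.

To prove \eqref{ratios} we convert a trial function $\varphi\in H^2_0(\Omega)$ for the plate into a trial function $v\in H^1_0(\Omega)$ for the membrane. Payne \cite{Pa} used partial derivatives of $\varphi$ for a similar purpose, and our choice is a nonlinear version of his. Let $\Phi$ and $z$ be the plate and membrane eigenfunctions of the unit ball. At each point $x$ with $\varphi(x)\neq0$, exactly one function $c\,\Phi(\,\cdot-X)$ has the same value and gradient as $|\varphi|$. We put $v(x)=c\,z(x-X)$.

The energy densities of $\varphi$ and $v$ then differ by a divergence plus a quadratic form in the derivatives of the centre $X=X(x)$. This follows the pattern of the Weierstrass--Hilbert theory of fields of extremals \cite{GH}. The quadratic form depends only on the ball, and we prove that it is positive for $n=2,3$. That step uses finitely many Taylor coefficients of Bessel functions, which we tabulate, and explicit bounds on the remainders.

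Section \ref{prel} introduces the radial functions and the identities they satisfy. Section \ref{est} contains the estimates for the ball, and Section \ref{proof} the proof of Theorem \ref{main} and its consequences. Section \ref{dim} discusses the restriction on the dimension.

\section{Notation and preliminary results}\label{prel}

Functions are extended by zero outside their domains, and $B_1$ is the unit ball. Both ratios in \eqref{ratios} are scale invariant. For $\varphi\in H^2_0(\Omega)$ we have $\int|\Delta\varphi|^2=\int|D^2\varphi|^2$.

\subsection{The radial profiles}

Set $\alpha=n/2-1$, let $j_\alpha$ be the first positive zero of the Bessel function $J_\alpha$, and let $\lambda=j_\alpha^2=\lambda_1(B_1)$. We denote by $z(r)$ the first Dirichlet eigenfunction of $B_1$ with $z'(1)=-1$. We write
\[
 \mathcal J(r)=\frac{J_\alpha(\kappa r)}{r^\alpha J_\alpha(\kappa)},\qquad
 \mathcal I(r)=\frac{I_\alpha(\kappa r)}{r^\alpha I_\alpha(\kappa)},
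\]
and treat the following two cases simultaneously.
\begin{itemize}
\item[(B)] \emph{Buckling:} $\kappa=j_{\alpha+1}$, $\tau=\kappa^2$, $\gamma=0$ and $\Phi=(1-\mathcal J)/\kappa^2$.
\item[(P)] \emph{Vibrating plate:} $\kappa\in(j_\alpha,j_{\alpha+1})$ is the first positive zero of $J_\alpha I_{\alpha+1}+J_{\alpha+1}I_\alpha$, and $\tau=0$, $\gamma=\kappa^4$, $\Phi=(\mathcal I-\mathcal J)/(2\kappa^2)$.
\end{itemize}
In both cases $\Phi\in H^2_0(B_1)$ and $\Delta^2\Phi+\tau\Delta\Phi=\gamma\Phi$. Also $\Phi>0$ on $[0,1)$, as the expansions in Section \ref{est} show. Put
\[
 P=-\Phi',\qquad K=-(\Delta\Phi+\tau\Phi)'.
\]
Then $\Phi(1)=P(1)=z(1)=0$, $P'(1)=-1$, and
\begin{equation}\label{odes}
\begin{gathered}
 z''+\frac{n-1}rz'=-\lambda z,\qquad K'+\frac{n-1}rK=-\gamma\Phi,\\
 P''+(n-1)\Big(\frac{P'}r-\frac P{r^2}\Big)=K-\tau P .
\end{gathered}
\end{equation}

\subsection{Three identities}

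We define
\begin{align*}
 \mathcal E&=P'^2+(n-1)P^2/r^2-\tau P^2-\gamma\Phi^2-z'^2+\lambda z^2,\\
 W&=PP'-zz'+\Phi K,\\
 H&=P'^2+\tau P^2-2PK+\gamma\Phi^2-z'^2-\lambda z^2,
\end{align*}
and
\begin{equation}\label{ab}
 b=\frac{r^2H}{n-1}+rW-P^2,\qquad a=W-\frac{n-1}r\,b .
\end{equation}
The functions $a/r$ and $b/r^2$ are entire in $r^2$, and $b(1)=0$. Finally, let
\[
 M=P'+\frac{P^2}\Phi,\qquad N=z'+\frac{zP}\Phi,\qquad L=b'+\frac{2bP}\Phi .
\]

\begin{lemma}\label{three}
On $(0,1)$ we have
\begin{align}
 a'+\frac{n-1}r(a+b')+\frac{(n-1)(n-2)}{r^2}\,b&=\mathcal E,\label{i0}\\
 a+b'+\frac{2(n-2)}r\,b&=\frac{2P^2}r,\label{i1}\\
 a'+\frac{2aP}\Phi+\frac{n-1}r\,L&=2P'M-2z'N.\label{i2}
\end{align}
\end{lemma}

\begin{proof}
Differentiating and using \eqref{odes}, we find
\[
 W'+\frac{n-1}rW=\mathcal E,\qquad
 \frac{rH'}{n-1}=-2P'^2+\frac{2PP'}r+2PK+2z'^2 .
\]
The first relation is \eqref{i0}. The definitions give
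\begin{equation}\label{EH}
 \mathcal E+H-(n-1)P^2/r^2=2P'^2-2z'^2-2PK,
\end{equation}
so the second relation becomes $H+rH'/(n-1)=-\mathcal E+(n-1)P^2/r^2+2PP'/r$. Applying $\frac d{dr}+\frac{n-3}r$ to the definition of $b$, we therefore get
\begin{equation}\label{odeb}
 b'+\frac{n-3}r\,b=\frac{2P^2}r-W,
\end{equation}
which is \eqref{i1}. By \eqref{ab}, the left-hand side of \eqref{i2} equals
\[
 W'+\frac{n-1}{r^2}\,b+\frac{2WP}\Phi=\mathcal E+H-(n-1)\frac{P^2}{r^2}+\frac{2WP}\Phi .
\]
Inserting \eqref{EH} and the definition of $W$ gives \eqref{i2}.
\end{proof}

\section{Quantitative estimates for the reference ball}\label{est}

From now on $n\in\{2,3\}$, and we label the four cases B2, B3, P2, P3. The coefficients of our quadratic form will be
\[
 \omega=\frac NM,\qquad \ell=\frac L{MP},\qquad \beta=\frac b{P^2}.
\]

\begin{proposition}\label{ball}
The function $M$ extends to a positive continuous function on $[0,1]$. There is $c_0>0$ such that, on $(0,1)$,
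\[
 1-\omega^2\ge c_0(1-r^2)^2,\qquad \ell^2\le1.44\,(1-\omega^2),\qquad -0.6\le\beta\le0.25 .
\]
\end{proposition}

We first expand the profiles at the boundary, so that the cancellations there are exact. The proposition then reduces to inequalities between a few Taylor coefficients.

\subsection{Expansions at the boundary}

Let $s=1-r^2$. A dot denotes $d/ds$, and $g_k$ is the coefficient of $s^k$ in a series $g$. Define entire functions $y,f,e,w$ of $s$ by
\[
 z=\frac{sy}2,\qquad \Phi=\frac{s^2f}8,\qquad P=\frac{rse}2,\qquad K=-rw .
\]
Then $e=f+s\dot f/2$, that is, $f_k=2e_k/(k+2)$. Set
\[
 p_k=-\Big(\frac\kappa2\Big)^k\frac{J_{\alpha+k}(\kappa)}{J_\alpha(\kappa)},\qquad
 q_k=\Big(-\frac\kappa2\Big)^k\frac{I_{\alpha+k}(\kappa)}{I_\alpha(\kappa)} .
\]
Lommel's expansion \cite[\S5.22]{Wa} states that $\mathcal J=-\sum p_ks^k/k!$ and $\mathcal I=\sum q_ks^k/k!$. Applied also to $z$, it gives
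\begin{gather*}
 y_k=\Big(\frac{j_\alpha}2\Big)^k\frac{J_{\alpha+k+1}(j_\alpha)}{(k+1)!\,J_{\alpha+1}(j_\alpha)},\\
 \text{(B):}\quad e_k=\frac{4p_{k+2}}{\kappa^2(k+1)!},\quad w=0;\qquad
 \text{(P):}\quad e_k=\frac{2(p_{k+2}+q_{k+2})}{\kappa^2(k+1)!},\quad w_k=\frac{p_{k+1}-q_{k+1}}{k!}.
\end{gather*}
We have exactly $y_0=e_0=1$, $y_1=n/4$ and, in case (B), $e_1=(n+2)/4$. To the digits shown, $j_\alpha=2.4048256$ for $n=2$, $j_\alpha=\pi$ for $n=3$, and
\[
 \kappa=3.8317060,\quad4.4934095,\quad3.1962206,\quad3.9266023
\]
in cases B2, B3, P2, P3. The first coefficients are as follows, with error less than $10^{-5}$.

\begin{center}\small
\begin{tabular}{lcccccccc}
\toprule
$k$&0&1&2&3&4&5&6&7\\
\midrule
$y_k$, $n=2$&1&.5&.09237&.00903&.00055&.00002&.00000&.00000\\
$y_k$, $n=3$&1&.75&.21377&.03283&.00318&.00021&.00001&.00000\\
$e_k$, B2&1&1&.38825&.08238&.01112&.00104&.00007&.00000\\
$e_k$, B3&1&1.25&.61705&.16838&.02949&.00361&.00033&.00002\\
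$e_k$, P2&1&.34197&.12263&.01296&.00151&.00008&.00000&.00000\\
$e_k$, P3&1&.51759&.23764&.03847&.00591&.00047&.00004&.00000\\
$w_k$, P2&2.63211&2.63211&2.63211&.45788&.08611&.00612&.00049&.00002\\
$w_k$, P3&2.92965&4.39448&5.49310&1.45610&.35643&.03899&.00414&.00025\\
\bottomrule
\end{tabular}
\end{center}

\begin{lemma}\label{major}
For all $k\ge0$,
\[
 |y_k|,\ |e_k|,\ |f_k|\le3.6\,\frac{(2/3)^k}{k!},\qquad |w_k|\le45\,\frac{(2/3)^k}{k!}.
\]
\end{lemma}

\begin{proof}
For $k\le6$ this follows from the table. At $k=6$ the two Bessel terms in case (P) have the same sign, so the bounds hold for the sum of their absolute values.

The quotients $\varrho_i=xJ_{i+1}(x)/(2J_i(x))$ tend to zero as $i\to\infty$ and satisfy $\varrho_i=(x^2/4)/(i+1-\varrho_{i+1})$. By backward induction, $0<\varrho_i\le2/3$ whenever $x^2/4\le\frac23(i+\frac13)$. The same bound holds for the corresponding quotients of the $I_i$, whose recursion has a plus sign in the denominator.

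When $k\ge6$ increases by one, each Bessel term of $k!\,y_k$, $k!\,e_k$ and $k!\,w_k$ is multiplied, in absolute value, by at most one such quotient. For $e_k$ in case (B) we have $i\ge8$ and $x^2/4<5.05$. In all other cases $i\ge7$ and $x^2/4<3.86$. The bounds thus propagate to every $k$.
\end{proof}

In particular, on $[0,1]$ we have $y\ge1$, $f\ge1$ and $e\ge1+e_1s+e_2s^2$.

\begin{lemma}\label{lemmu}
We have $b=(1-s)s^3\mu(s)/4$ with $\mu$ entire. In case (B), $\mu_0=-1/3$ and $\mu<0$ on $[0,1]$. In case (P), $\mu_0>0$. Moreover,
\[
 |\mu_0|\le m_0,\qquad \sum_{k\ge2}(k-1)|\mu_k-\mu_{k-1}|\le m,
\]
where $(m_0,m)$ equals $(0.334,0.97)$, $(0.334,1.58)$, $(0.106,0.18)$, $(0.156,0.37)$ in cases B2, B3, P2, P3.
\end{lemma}

\begin{proof}
Write $b=r^2g(s)$ with $g$ entire. Equation \eqref{odeb} becomes
\[
 (n-1)g-2(1-s)\dot g=\frac{s^2e^2}2-\frac d{ds}(z^2-P^2)+\Phi w=:\frac{s^2\rho(s)}4,
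\]
where
\[
 \rho_k=(k+3)\big[(e^2)_{k+1}-(y^2)_{k+1}\big]-(k+1)(e^2)_k+\tfrac12(fw)_k .
\]
Since $g(0)=0$, it follows that $g=s^3\mu/4$, with
\begin{equation}\label{rec}
 (2k+6)\mu_k=(2k+n+3)\mu_{k-1}-\rho_k,\qquad \mu_{-1}=0 .
\end{equation}
In case (B), $\rho_0=6(e_1-y_1)-1=2$, so $\mu_0=-1/3$. The recursion gives the following values, with error less than $2\cdot10^{-4}$.

\begin{center}\small
\begin{tabular}{lcccccccc}
\toprule
$k$&0&1&2&3&4&5&6&7\\
\midrule
$-\mu_k$, B2&.3333&.4626&.2988&.1196&.0335&.0070&.0011&.0002\\
$-\mu_k$, B3&.3333&.6116&.5192&.2724&.0998&.0273&.0059&.0010\\
$\mu_k$, P2&.1054&.0974&.0270&.0058&.0009&.0001&.0000&.0000\\
$\mu_k$, P3&.1549&.1993&.0861&.0270&.0060&.0011&.0001&.0000\\
\bottomrule
\end{tabular}
\end{center}
Hence $\sum_{k=2}^7(k-1)|\mu_k-\mu_{k-1}|$ is at most $0.93$, $1.54$, $0.14$, $0.33$, respectively.

For the remaining terms, let $G_k=3.6^2(4/3)^k/k!$. Lemma \ref{major} gives, for $k\ge8$,
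\[
 |\rho_k|\le(k+7.25)G_k+2(k+3)G_{k+1}\le0.06\cdot6^{8-k}.
\]
By \eqref{rec}, $(2k+4)|\mu_{k-1}|\le(2k+6)|\mu_k|+|\rho_k|$. Since $k\mu_k\to0$, iteration yields
\[
 |\mu_{k-1}|\le\frac1{2k+4}\sum_{i\ge k}|\rho_i|\le0.0036\cdot6^{8-k}\qquad(k\ge8).
\]
Together with the table, this shows that $\mu<0$ in case (B). Using \eqref{rec} once more,
\[
 \sum_{k\ge8}(k-1)|\mu_k-\mu_{k-1}|\le\frac12\sum_{k\ge8}\big(|\rho_k|+|\mu_{k-1}|\big)<0.04 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{ball}}

Let $F=\dot f/f$ and $h=(1-s)\mu$. Since $P/\Phi=2r(2+sF)/s$, we have
\begin{gather*}
 M=\Big(1-\frac s2\Big)e-s(1-s)\dot e+s(1-s)Fe,\qquad N=r\widetilde N,\qquad \widetilde N=y-s\dot y+sFy,\\
 \ell=\frac{s\,(h-s\dot h+2sFh)}{eM},\qquad \beta=\frac{s\mu}{e^2}.
\end{gather*}
Set $D=M-(1-s/2)\widetilde N$. Then $D=A+sFA^*$, where
\[
 A=\Big(1-\frac s2\Big)(e-y+s\dot y)-s(1-s)\dot e=O(s^2),\qquad
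 A^*=(1-s)e-\Big(1-\frac s2\Big)y=O(s).
\]

\emph{Step 1: linear estimates.} By Abel summation, a lower bound for all partial sums of the coefficients of a power series is a lower bound for the series on $[0,1]$. The first two rows of the next table define constants $F^\pm$. The other rows give such lower bounds. Each series is linear in the $y_k$ and $e_k$, so its partial sums are read from the first table. By Lemma \ref{major}, the untabulated coefficients contribute less than $0.001$.

\begin{center}\small
\begin{tabular}{lcccc}
\toprule
&B2&B3&P2&P3\\
\midrule
$F^-$&0.6&0.75&0.2&0.3\\
$F^+$&0.7&0.85&0.3&0.44\\
\midrule
$\dot f-F^-f$&0.02&0.02&0.02&0.04\\
$F^+f-\dot f$&0.03&0.01&0.01&0.005\\
$s^{-2}(y-s\dot y+sF^-y-1-sF^-)$&0.2&0.3&0.005&0.005\\
$s^{-2}(A+sF^\pm A^*)$&0.2&0.2&$-0.06$&$-0.09$\\
\bottomrule
\end{tabular}
\end{center}
Consequently $F^-\le F\le F^+$ and $\widetilde N\ge1+F^-s$ on $[0,1]$. Since $D$ is affine in $F$, we also have $D\ge0$ in case (B) and $D\ge-0.09s^2$ in case (P).

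\emph{Step 2: estimate of $\omega$.} Step 1 gives $M\ge0.41$. Moreover,
\begin{equation}\label{om}
 M^2(1-\omega^2)=M^2-(1-s)\widetilde N^2
 =\frac{s^2}4\widetilde N^2+(2-s)\widetilde ND+D^2\ge\delta s^2\widetilde N^2,
\end{equation}
with $\delta=0.25$ in case (B) and $\delta=0.07$ in case (P). This proves the first inequality.

\emph{Step 3: estimate of $\ell$.} We have $h-s\dot h=\mu_0-\sum_{k\ge2}(k-1)(\mu_k-\mu_{k-1})s^k$. Also $|\mu_k|\le\sum_{i>k}|\mu_i-\mu_{i-1}|$, so $\sum_{k\ge1}|\mu_k|\le m$ and $|\mu|\le m_0+ms$. Since $s(1-s)\le1/4$,
\[
 |h-s\dot h+2sFh|\le m_0+ms^2+\frac{F^+}2(m_0+ms).
\]
Let $\theta=0.6$ in case (B) and $\theta=0.3$ in case (P). Subtract the right-hand side from $\theta(1+e_1s+e_2s^2)(1+F^-s)$. The result is at least
\begin{align*}
 \text{B2: }&0.149+0.620s-0.378s^2,&\text{B3: }&0.124+0.528s-0.648s^2,\\
 \text{P2: }&0.178+0.135s-0.123s^2,&\text{P3: }&0.109+0.163s-0.253s^2 .
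\end{align*}
These polynomials are positive on $[0,1]$. Thus $|h-s\dot h+2sFh|\le\theta e\widetilde N$, that is, $|\ell|\le\theta s\widetilde N/M$. By \eqref{om}, $\ell^2\le(\theta^2/\delta)(1-\omega^2)\le1.44(1-\omega^2)$.

\emph{Step 4: estimate of $\beta$.} We have $|\beta|\le(m_0+m)s/(1+e_1s)^2$. In case (B), $\beta\le0$ and $|\beta|\le(m_0+m)/(1+2e_1)<0.6$. In case (P), $e_1<1$, so $|\beta|\le(m_0+m)/(1+e_1)^2<0.25$. \qed

\section{Sharp inequalities for the plate}\label{proof}

We now construct the trial function $v$, compare its energy density with that of $\varphi$, and integrate the resulting inequality.

\subsection{The osculating ball}

By Proposition \ref{ball}, $(P/\Phi)'=M/\Phi>0$ on $[0,1)$. The function $P/\Phi$ is odd and tends to $+\infty$ as $r\to1$. Hence $\xi\mapsto\nabla\Phi(\xi)/\Phi(\xi)$ is a smooth diffeomorphism of $B_1$ onto $\R^n$.

Given $\varphi$, define $\xi(x)\in B_1$ and $c(x)>0$ on $\{\varphi\ne0\}$ by
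\begin{equation}\label{osc}
 |\varphi|=c\,\Phi(\xi),\qquad \nabla|\varphi|=c\,(\nabla\Phi)(\xi).
\end{equation}
On this set put
\[
 r=|\xi|,\qquad X=x-\xi,\qquad v=c\,z(r),
\]
and put $v=|\nabla\varphi|$ on $\{\varphi=0\}$.

Thus $v=\Theta(|\varphi|,|\nabla\varphi|)$, where $\Theta$ is the one-homogeneous function on the closed quadrant with $\Theta(\Phi(r),P(r))=z(r)$ and $\Theta(0,1)=1$. This function is Lipschitz. Indeed, after cancelling powers of $s$, the quotient $z/(\Phi^2+P^2)^{1/2}$ is smooth on $[0,1]$ and equals $1$ at $r=1$. Likewise, the polar angle $\arctan(P/\Phi)$ has derivative $M\Phi/(\Phi^2+P^2)$, which is bounded below by a positive constant.

For smooth $\varphi$, the vector field
\[
 V=c^2\Big[\frac{a(r)}r\,\xi+\frac{b(r)}{r^2}\big(\xi\dv\xi-(D\xi)\xi\big)\Big]
\]
is smooth on $\{\varphi\ne0\}$, including at critical points of $\varphi$.

\begin{lemma}\label{point}
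There is a constant $c_1>0$ such that every smooth $\varphi$ satisfies, on $\{\varphi\ne0\}$,
\begin{equation}\label{pw}
 |D^2\varphi|^2-\tau|\nabla\varphi|^2-\gamma\varphi^2-|\nabla v|^2+\lambda v^2\ \ge\ \dv V+c_1v^2|DX|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\varphi>0$. Since $\dv(\xi\dv\xi-(D\xi)\xi)=(\dv\xi)^2-\tr((D\xi)^2)$, both sides of \eqref{pw} are continuous functions of $(\varphi,\nabla\varphi,D^2\varphi)$. It therefore suffices to consider points where $\nabla\varphi\ne0$.

Let $\nu=-\nabla\varphi/|\nabla\varphi|$, so that $\xi=r\nu$. Let $S$ be the restriction of $D\nu$ to $\nu^\perp$, which is symmetric, and let $\Pi$ be the identity of $\nu^\perp$. Define a scalar $\sigma$, a vector $\eta\perp\nu$ and a symmetric matrix $E$ by
\[
 \nabla r=(1+\sigma)\nu+\eta,\qquad S=\frac\Pi r+E .
\]
Differentiating $\varphi=c\,\Phi(r)$ and comparing with $\nabla\varphi=-cP\nu$, we get
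\[
 \nabla c=c\,\frac P\Phi\,(\sigma\nu+\eta).
\]
It follows that
\begin{gather*}
 \nabla(cP)=c\big[(P'+M\sigma)\nu+M\eta\big],\qquad
 \nabla v=c\big[(z'+N\sigma)\nu+N\eta\big],\\
 \nabla(c^2b)=c^2\big[(b'+L\sigma)\nu+L\eta\big].
\end{gather*}
The symmetry of $D^2\varphi=-D(cP\nu)$ gives $\partial_\nu\nu=M\eta/P$. Hence the left-hand side of \eqref{pw}, divided by $c^2$, is
\begin{equation}\label{lhs}
\begin{split}
 &(P'+M\sigma)^2+2M^2|\eta|^2+P^2\Big|\frac\Pi r+E\Big|^2-\tau P^2-\gamma\Phi^2\\
 &\qquad-(z'+N\sigma)^2-N^2|\eta|^2+\lambda z^2 .
\end{split}
\end{equation}

Next, $V=c^2a\,\nu+c^2b\,(\nu\tr S-\partial_\nu\nu)$. We use the classical identity
\[
 \dv(\nu\tr S-\partial_\nu\nu)=(\dv\nu)^2-\tr((D\nu)^2)=(\tr S)^2-|S|^2
\]
(compare \cite{Re}). It gives
\begin{equation}\label{rhs}
\begin{split}
 \frac{\dv V}{c^2}={}&a'+\Big(a'+\frac{2aP}\Phi\Big)\sigma+(a+b'+L\sigma)\Big(\frac{n-1}r+\tr E\Big)-\frac{LM}P|\eta|^2\\
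 &+b\Big[\frac{(n-1)(n-2)}{r^2}+\frac{2(n-2)}r\tr E+(\tr E)^2-|E|^2\Big].
\end{split}
\end{equation}

Regard \eqref{lhs} and \eqref{rhs} as polynomials in $(\sigma,\eta,E)$. Their constant terms agree by \eqref{i0}. Their linear terms in $\tr E$ agree by \eqref{i1}, and those in $\sigma$ agree by \eqref{i2}. If $E^\circ$ denotes the trace-free part of $E$, their difference is therefore
\begin{equation}\label{Q}
\begin{split}
 Q={}&(1-\omega^2)(M\sigma)^2-\ell\,(M\sigma)(P\tr E)+\frac{1-(n-2)\beta}{n-1}\,(P\tr E)^2\\
 &+(1+\beta)P^2|E^\circ|^2+(2-\omega^2+\ell)M^2|\eta|^2 .
\end{split}
\end{equation}

By Proposition \ref{ball}, the coefficient of $(P\tr E)^2$ is at least $3/8$, and $\ell^2\le0.96\cdot4\cdot\frac38(1-\omega^2)$. Also $1+\beta\ge0.4$. With $t=(1-\omega^2)^{1/2}$, we have $2-\omega^2+\ell\ge1+t^2-1.2t\ge0.64$. Thus $Q$ is at least a positive constant times
\[
 s^2\sigma^2+|\eta|^2+P^2|E|^2 .
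\]
On the other hand,
\[
 \frac{v^2|DX|^2}{c^2}=z^2\Big(\sigma^2+|\eta|^2+r^2|E|^2+\frac{r^2M^2}{P^2}|\eta|^2\Big).
\]
Since $z/s$, $M$ and $rz/P=y/e$ are bounded, \eqref{pw} follows.
\end{proof}

Integrating gives an inequality with a remainder term. Functions in $H^2_0(\Omega)$ are continuous because $n\le3$, so $\{\varphi\ne0\}$ is open. On this set $DX$ is defined almost everywhere by the chain rule.

\begin{theorem}\label{integ}
If $\varphi\in H^2_0(\Omega)$, then $v\in H^1_0(\Omega)$ and
\begin{equation}\label{int}
 \int_\Omega\big(|\Delta\varphi|^2-\tau|\nabla\varphi|^2-\gamma\varphi^2\big)
 \ge\int_\Omega\big(|\nabla v|^2-\lambda v^2\big)+c_1\int_{\{\varphi\ne0\}}v^2|DX|^2 .
\end{equation}
\end{theorem}

\begin{proof}
First let $\varphi\in C_c^\infty(\Omega)$. Then $v$ is Lipschitz and compactly supported in $\Omega$. Almost everywhere on $\{\varphi=0\}$, the functions $\nabla\varphi$, $D^2\varphi$, $v$ and $\nabla v$ vanish.

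We integrate \eqref{pw} over $U_\varepsilon=\{|\varphi|>\varepsilon\}$, where $\varepsilon>0$ is a regular value of $|\varphi|$. The outer normal on $\partial U_\varepsilon$ is $\nu=\xi/r$, and there
\[
 V\cdot\nu=c^2(a+b\tr S).
\]
By \eqref{i1} and Lemma \ref{lemmu},
\[
 \lim_{r\to1}\frac a{P^2}=2+6\mu_0=:a_*\ge0 .
\]
The functions $a-a_*P^2$ and $b$ are $O(r)$ at $r=0$ and $O(s^3)$ at $r=1$. Hence they are bounded in absolute value by $CP\Phi$. On $\partial U_\varepsilon$ we have $c^2P\Phi=\varepsilon|\nabla\varphi|$ and $|\nabla\varphi||S|\le|D^2\varphi|$. Therefore
\[
 V\cdot\nu\ge a_*|\nabla\varphi|^2-C\varepsilon\big(|\nabla\varphi|+|D^2\varphi|\big)\ge-C_\varphi\,\varepsilon .
\]
This one-sided bound is what allows $\varphi$ to change sign.

By the coarea formula, $\int_0^\infty\mathcal H^{n-1}(\partial U_\varepsilon)\,d\varepsilon<\infty$. Thus $\varepsilon\,\mathcal H^{n-1}(\partial U_\varepsilon)\to0$ along some sequence of regular values tending to zero. Along this sequence, $\liminf\int_{U_\varepsilon}\dv V\ge0$, and \eqref{int} follows.

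For general $\varphi$, take $\varphi_k\in C_c^\infty(\Omega)$ converging to $\varphi$ in $H^2$, with derivatives up to order two converging almost everywhere. Since $\Theta$ is Lipschitz, the corresponding $v_k$ converge to $v$ in $L^2$ and are bounded in $H^1_0(\Omega)$. Hence $v\in H^1_0(\Omega)$. We pass to the limit in \eqref{int} by weak lower semicontinuity and Fatou's lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Rescale $\Omega$ so that $\lambda_1(\Omega)=\lambda$. The right-hand side of \eqref{int} is then non-negative for every $\varphi\in H^2_0(\Omega)$. This means that $\Lambda_1(\Omega)\ge\tau$ in case (B) and $\Gamma_1(\Omega)\ge\gamma$ in case (P). For $\Omega=B_1$ the function $\Phi$ attains these bounds, so they equal $\Lambda_1(B_1)$ and $\Gamma_1(B_1)$. This proves \eqref{ratios}.

Suppose that equality holds, and let $\varphi$ be a corresponding first eigenfunction. It is smooth in $\Omega$, continuous in $\R^n$ and zero outside $\Omega$. Let $U$ be a connected component of $\{\varphi\ne0\}$. By \eqref{int}, $X$ equals a constant $x_0$ on $U$. Then $\xi=x-x_0$, and differentiating \eqref{osc} shows that $c$ is constant too. So $U\subset B_1(x_0)$ and $|\varphi|=c\,\Phi(\,\cdot-x_0)$ in $U$. Since $\varphi$ vanishes on $\partial U$ and $\Phi>0$ in $B_1$, we obtain $U=B_1(x_0)$.

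The zero extension of $z(\,\cdot-x_0)$ belongs to $H^1_0(\Omega)$ and has Rayleigh quotient $\lambda_1(\Omega)$. It is therefore a non-negative first eigenfunction of $\Omega$. By the strong maximum principle, it is positive on the whole component of $\Omega$ containing $B_1(x_0)$. That component is thus $B_1(x_0)$.

Conversely, if $\lambda_1(\Omega)=\lambda$ and a component of $\Omega$ is a unit ball, then a translate of $\Phi$ is admissible in $\Omega$ and gives equality. \qed

\subsection{Further consequences}\label{cons}

Let $\mathcal F$ denote either $\Lambda_1$ or $\Gamma_1^{1/2}$. Theorem \ref{main} says that $\mathcal F(\Omega)/\mathcal F(B)\ge\lambda_1(\Omega)/\lambda_1(B)$ for every ball $B$. Hence every lower bound for $\lambda_1$ that is attained by balls passes to $\mathcal F$, together with its remainder term.

Let $w_\Omega$ be the torsion function of $\Omega$, and let $B^T(x)$ be the ball centred at $x$ with torsional rigidity $T(\Omega)$. Let $\mathcal A(\Omega)$ be the Fraenkel asymmetry, that is, the minimum of $|\Omega\triangle B|/|\Omega|$ over balls with $|B|=|\Omega|$.

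\begin{corollary}
Let $n\in\{2,3\}$. There is $c_n>0$ such that every bounded, non-empty open set $\Omega\subset\R^n$ satisfies
\begin{align*}
 T(\Omega)^{\frac2{n+2}}\mathcal F(\Omega)-T(B)^{\frac2{n+2}}\mathcal F(B)
 &\ge c_n\bigg(\inf_{x\in\R^n}\frac{\|w_\Omega-w_{B^T(x)}\|_{L^1}}{T(\Omega)}\bigg)^4,\\
 |\Omega|^{\frac2n}\mathcal F(\Omega)-|B|^{\frac2n}\mathcal F(B)&\ge c_n\,\mathcal A(\Omega)^2 .
\end{align*}
\end{corollary}

\begin{proof}
With $\lambda_1$ in place of $\mathcal F$, these are \cite[Theorem 1.3]{Am} and the main theorem of \cite{BDV}. Multiply them by the constant $\mathcal F(B)/\lambda_1(B)$ and apply Theorem \ref{main}.
\end{proof}

The first inequality contains Corollary \ref{corKJ}. For $\mathcal F=\Lambda_1$, the second contains the P\'olya--Szeg\H{o} buckling conjecture in dimensions two and three. For $\mathcal F=\Gamma_1^{1/2}$, it contains the theorems of \cite{Na,AB95}.

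Theorem \ref{main} also sharpens Payne's inequality $\Lambda_1\ge\lambda_2$. Indeed, $\Lambda_1(B)=\lambda_2(B)$, and the ball maximizes $\lambda_2/\lambda_1$ by the theorem of Ashbaugh and Benguria \cite{AB92}. Therefore, for $n=2,3$,
\[
 \lambda_2(\Omega)\ \le\ \Big(\frac{j_{\alpha+1}}{j_\alpha}\Big)^2\lambda_1(\Omega)\ \le\ \Lambda_1(\Omega).
\]

\section{On the role of the dimension}\label{dim}

We do not prove \eqref{ratios} for $n\ge4$. Lemma \ref{three} and the algebra leading to \eqref{Q} hold in every dimension, but the form $Q$ is not non-negative in all of them. In case (B), the Bessel recursion gives
\[
 y_2=\frac{n(n+2)-\lambda}{24},\qquad e_2=\frac{(n+2)(n+4)-\tau}{24}.
\]
The formulas of Section \ref{est} then show that, as $s\to0$,
\[
 1-\omega^2=\frac{\tau-\lambda-n+1}{12}\,s^2+O(s^3),\qquad \ell=-\frac s3+O(s^2),\qquad \beta=O(s).
\]
So $Q\ge0$ near the boundary requires $\tau-\lambda\ge\frac43(n-1)$. This fails for large $n$, since $\tau-\lambda=j_{\alpha+1}^2-j_\alpha^2\sim n$. The computation gives no counterexample to \eqref{ratios}, but it shows that a proof in all dimensions needs more than the pointwise positivity of $Q$.

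\begin{thebibliography}{99}
\bibitem{Am} V. Amato, L. Barbato, E. Cristoforoni, A. L. Masiello, C. Nitsch, C. Trombetti, F. Villone, \emph{A unified quantitative approach to Chiti and Kohler--Jobin inequalities}, arXiv:2610.31063 (2026).
\bibitem{AB92} M. S. Ashbaugh, R. D. Benguria, \emph{A sharp bound for the ratio of the first two eigenvalues of Dirichlet Laplacians and extensions}, Ann. of Math. 135 (1992).
\bibitem{AB95} M. S. Ashbaugh, R. D. Benguria, \emph{On Rayleigh's conjecture for the clamped plate and its generalization to three dimensions}, Duke Math. J. 78 (1995).
\bibitem{ABu} M. S. Ashbaugh, D. Bucur, \emph{On the isoperimetric inequality for the buckling of a clamped plate}, Z. Angew. Math. Phys. 54 (2003).
\bibitem{AL} M. S. Ashbaugh, R. S. Laugesen, \emph{Fundamental tones and buckling loads of clamped plates}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 23 (1996).
\bibitem{Br} L. Brasco, \emph{On torsional rigidity and principal frequencies: an invitation to the Kohler-Jobin rearrangement technique}, ESAIM Control Optim. Calc. Var. 20 (2014).
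\bibitem{BDV} L. Brasco, G. De Philippis, B. Velichkov, \emph{Faber--Krahn inequalities in sharp quantitative form}, Duke Math. J. 164 (2015).
\bibitem{Ch} G. Chiti, \emph{A reverse H\"older inequality for the eigenfunctions of linear second order elliptic operators}, Z. Angew. Math. Phys. 33 (1982).
\bibitem{GH} M. Giaquinta, S. Hildebrandt, \emph{Calculus of Variations I}, Springer, 1996.
\bibitem{KJ} M.-T. Kohler-Jobin, \emph{Une m\'ethode de comparaison isop\'erim\'etrique de fonctionnelles de domaines de la physique math\'ematique I}, Z. Angew. Math. Phys. 29 (1978).
\bibitem{Na} N. S. Nadirashvili, \emph{Rayleigh's conjecture on the principal frequency of the clamped plate}, Arch. Rational Mech. Anal. 129 (1995).
\bibitem{Pa} L. E. Payne, \emph{Inequalities for eigenvalues of membranes and plates}, J. Rational Mech. Anal. 4 (1955).
\bibitem{PS} G. P\'olya, G. Szeg\H{o}, \emph{Isoperimetric Inequalities in Mathematical Physics}, Princeton University Press, 1951.
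\bibitem{Re} R. C. Reilly, \emph{On the Hessian of a function and the curvatures of its graph}, Michigan Math. J. 20 (1973).
\bibitem{Sz} G. Szeg\H{o}, \emph{On membranes and plates}, Proc. Nat. Acad. Sci. U.S.A. 36 (1950).
\bibitem{Ta} G. Talenti, \emph{On the first eigenvalue of the clamped plate}, Ann. Mat. Pura Appl. 129 (1981).
\bibitem{Wa} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.
\end{thebibliography}

\end{document}
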